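\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem*{maincorollary}{Corollary}
\swapnumbers
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\renewcommand{\theenumi}{\roman{enumi}}

\let\al\alpha \let\be\beta \let\ga\gamma \let\de\delta \let\Ga\Gamma
\newcommand{\tG}{\widetilde\Gamma}
\newcommand{\hA}{\widehat A}
\DeclareMathOperator{\ext}{ext}

\begin{document}

\title[Thick relators and Burnside groups]{Small cancellation with thick relators and free Burnside groups of odd exponent $n\ge325$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $m\ge2$ and odd $n\ge325$, we present the free Burnside group $B(m,n)$ by a graded family of labeled graphs satisfying a small cancellation condition. It follows that $B(m,n)$ is infinite. The proof is self-contained.
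\end{abstract}

\maketitle

\section{Introduction}

The free Burnside group $B(m,n)$ is the quotient of the free group of rank $m$ by the subgroup generated by all $n$-th powers. The Burnside problem asks when it is finite. It is finite for $n=2,3,4,6$. Novikov and Adian \cite{NA} proved that it is infinite for $m\ge2$ and odd $n\ge4381$, and Adian \cite{Ad75} lowered the bound to $665$. Geometric proofs for much larger exponents were given by Ol'shanskii \cite{Ol}, Delzant and Gromov \cite{DG} and Coulon \cite{Cou}. Lysenok \cite{Lys} showed that for odd $n>2000$ the group has a graded presentation satisfying an explicit iterated small cancellation condition.

The bound $665$ was lowered to $557$ by Atkarskaya, Rips and Tent \cite{ART}. Their method of canonical forms has recently been refined. Judin and Rocca \cite{JR} present estimates leading to $491$, and a series of papers by Matveeva, Miasnikov and Stepanov \cite{MMS,MM} reaches $449$, $413$ and $377$. Earlier, Adian \cite{Ad15} outlined a modification of the Novikov--Adian theory for odd $n\ge101$. To our knowledge, a complete proof of that bound has not appeared.

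The purpose of this paper is to give a complete proof for odd $n\ge325$. As in \cite{Lys}, we do so by presenting $B(m,n)$ as an iterated small cancellation group, but our condition is different: relators are thick graphs which contain every earlier relator that has a long overlap with them. Diagrams can then be handled by a single application of Euler's formula.

One would like to know whether $B(m,n)$ is infinite for every odd $n\ge5$. We do not settle this, and our method does not reach the bound announced in \cite{Ad15}.

\section{The small cancellation condition}\label{s:cond}

\subsection{}
We fix an odd $n\ge325$ and a free group $G_0$ of rank $m\ge2$ with a basis. A \emph{graph} is connected, labeled by the basis, and folded: distinct edges leaving a vertex have distinct labels. Maps of graphs preserve labels. Two subgraphs \emph{meet} if they have a common vertex.

\subsection{}
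The relations of a \emph{graded presentation} are indexed by the ordinals $1\le\al<\kappa$, called \emph{classes}, where $\kappa$ is countable. Let $G_{<\al}$ be the quotient of $G_0$ by the relations of classes less than $\al$, and put $G_\al=G_{<\al+1}$. The Cayley graphs of these groups are $\Ga_{<\al}$ and $\Ga_\al$. A class $\al$ consists of:
\begin{itemize}
\item an element $a_\al\in G_{<\al}$, which gives the relation $a_\al^n=1$;
\item an $a_\al$-invariant connected subgraph $C_\al\subset\Ga_{<\al}$, the \emph{cylinder};
\item an integer function $\pi$ on the vertices of $C_\al$ with $\pi(a_\al x)=\pi(x)+1$;
\item an integer $r(\al)\ge1$, the \emph{rank}, which is non-decreasing in $\al$.
\end{itemize}
We put $Y_\al=C_\al/\langle a_\al^n\rangle$.

\subsection{}
The \emph{extent} of a path from $x$ to $y$ in $C_\al$ is $|\pi(x)-\pi(y)|$. The extent of a path in $Y_\al$ is that of its lift. For $\be<\al$, the \emph{cells of class $\be$} in $\Ga_{<\al}$ are the translates of the image of $Y_\be$. Edges are regarded as cells of class $0$ and rank $0$. The translates of $C_\al$ in $\Ga_{<\al}$ are the \emph{unrolled cells} of class $\al$.

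Let $E$ be a cell of positive class or an unrolled cell. We write $\ext_E(Z)$ for the supremum of the extents in $E$ of paths in $E\cap Z$. A vertex of $E$ is \emph{within $b$} of a subset of $E$ if it is joined to that subset by a path in $E$ of extent at most $b$.

\subsection{}
A graph $Z$ with a map to $\Ga_{<\al}$ is \emph{$b$-closed} in $\Ga_{<\al}$ if the following holds for $0<\be<\al$: whenever a path of extent greater than $b$ in $Y_\be$ has the same label as a path in $Z$, some map $Y_\be\to Z$ carries the first path to the second. For a subgraph $Z$ this says that $Z$ contains every cell $E$ with $\ext_E(Z)>b$. We say \emph{closed} for $63$-closed and \emph{semiclosed} for $129$-closed.

\subsection{}
Let $N_t(Z)$ be the union of all cells of rank at most $t$ that meet $Z$. We put
\[
Z^{(s)}=N_1(N_2(\dots N_s(Z)\dots))\quad(s\ge1),\qquad Z^{(s)}=Z\quad(s\le0).
\]
Unrolled cells are never used in forming these neighborhoods.

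\subsection{}\label{ss:T}
Our condition is that the following hold in $\Ga_{<\al}$ for every class $\al$.
\begin{itemize}
\item[(T1)] $C_\al$ is closed, and $\ext_E(C_\al)\le27$ for every cell $E$ of rank $r(\al)$.
\item[(T2)] $\ext_{C_\al}(M)\le3$ if $M$ is a cell, or if $M=gC_\al$ with $g\notin\langle a_\al\rangle$.
\item[(T3)] $\ext_{C_\al}(M^{(r(\al)-2)})\le3$ for every cell $M$ of rank less than $r(\al)$.
\item[(T4)] Any vertices $x,y$ of $C_\al$ with $\pi(x)\le\pi(y)$ lie in a closed subgraph of $C_\al$ on which $\pi(x)-2\le\pi\le\pi(y)+2$.
\end{itemize}
The condition for classes less than $\al$ implies that each $Y_\be$ with $\be<\al$ embeds in $\Ga_{<\al}$ (Corollary~\ref{co:helly}). So the extents in (T1)--(T4) are well defined.

\section{Main results}

\begin{theorem}\label{th:pres}
For $m\ge2$ and odd $n\ge325$, the group $B(m,n)$ has a graded presentation satisfying \textup{(T1)--(T4)}.
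\end{theorem}

\begin{theorem}\label{th:power}
Let $m\ge2$ and let $n\ge325$ be odd. A nonempty freely reduced word equal to $1$ in $B(m,n)$ has a subword $V^{15}$ with $V$ nonempty.
\end{theorem}

\begin{maincorollary}
The group $B(m,n)$ is infinite for $m\ge2$ and odd $n\ge325$.
\end{maincorollary}

Indeed, there are infinitely many cube-free positive words in two letters \cite{Thue}. If $u$ and $v$ are two of them, the reduced form of $u^{-1}v$ changes sign at most once. It therefore contains no fifteenth power, and $u\ne v$ in $B(m,n)$.

\subsection*{Some remarks}
Besides Thue's theorem, we use only van Kampen's lemma \cite{LS} and the theorem of Fine and Wilf \cite{FW}: a word with periods $p$ and $q$ and of length at least $p+q$ has period $\gcd(p,q)$. For $n>2000$, the paper \cite{Lys} obtains a higher power than Theorem~\ref{th:power} does. Our gain is in the range of $n$.

Several ideas come from earlier work. Relators that contain smaller relators were introduced by McCammond \cite{McC}, who announced an application to all $n\ge1260$. The reduction of diagrams in Section~\ref{s:diag} is that of graphical small cancellation theory \cite{Gru}, where Helly properties are well known \cite{OP}. Section~\ref{s:nbhd} adapts the convexity of neighborhoods in bridged graphs \cite{FJ}. Forcing geodesics through a vertex by a large angle is familiar from rotating families \cite{DGO}. Ranking periods by depth of periodicity goes back to \cite{NA} and is also used in \cite{Lys,ART}.

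Sections \ref{s:diag}--\ref{s:geod} derive the consequences of (T1)--(T4). In Section~\ref{s:marked} we show that each element not yet made periodic has a lift whose axis passes through a cell with a large gap. Such a cell lies on all nearby geodesics. In Section~\ref{s:overlap} this gives a Fine--Wilf theorem which bounds overlaps by $3$ periods. The induction is completed in Section~\ref{s:final}. All other constants come from this $3$: gaps are large when they exceed $15=5\cdot3$, and
\[
27=15+4\cdot3,\quad 63=2\cdot27+3\cdot3,\quad 129=2\cdot63+3,\quad 324=2\cdot129+63+3.
\]

\section{Diagrams}\label{s:diag}

In Sections \ref{s:diag}--\ref{s:marked} we assume that (T1)--(T4) hold for all classes less than $\al$.

\subsection{}\label{ss:pieces}
Let $0<\be\le\ga<\al$, and let paths in $Y_\be$ and $Y_\ga$ have the same label. By (T1) and (T2), either some map $Y_\be\to Y_\ga$ carries the first path to the second, or their extents are at most $63$ and $3$, respectively. If $\be<\ga$, the second extent is at most $3$ in any case. In particular, every $Y_\be$ is closed in $\Ga_{<\al}$.

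\begin{proposition}[polygons]\label{pr:polygon}
Let $Z_1,\dots,Z_q$ be semiclosed graphs. Assume that either $q\le3$ and at most two of them are not closed, or $q=4$ and at most one is not closed. Let $u_i$ be a path in $Z_i$, and let the product of the labels of $u_1,\dots,u_q$ be trivial in $G_{<\al}$. Then the $u_i$ can be replaced by paths with the same endpoints for which this product is freely trivial.
\end{proposition}

\begin{proof}
By adding one-vertex graphs we may assume that $q$ is $3$ or $4$. The labels of closed paths in the graphs $Y_\be$ define $G_{<\al}$. So there is a van Kampen diagram with boundary $u_1\cdots u_q$ in which each face comes with a closed path in some $Y_\be$ reading its boundary. We call $\be$ the class of the face.

Multisets of classes are well ordered by comparing the highest classes first. Letting the $u_i$ vary with fixed endpoints, choose a diagram with the least multiset, and then with the fewest edges. We show by induction on the multiset, for all polygons at once, that the diagram has no faces.

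Join the $q$ corners to a point at infinity. This divides the exterior into $q$ regions, the \emph{sides}. By minimality no vertex has degree one. An \emph{arc} is a maximal path whose inner vertices have degree two. Minimality also gives the following.

(a) \emph{The boundary of a face has extent at least $n$.} Its extent is a multiple of $n$. If it were zero, its label would be trivial in $G_{<\be}$, and the face could be replaced by faces of smaller classes.

(b) \emph{No face is adjacent to itself along an edge, and no face has two arcs on the same side.} Otherwise a subpath of its boundary, alone or together with a subpath of some $u_i$, encloses a subdiagram not containing the face. Apply the inductive hypothesis to this subdiagram, using $Y_\be$ and $Z_i$. In the first case the subpath is closed in $Y_\be$, so the subdiagram and the edge can be deleted. In the second case the two subpaths can be changed so that the subdiagram has no faces, and the two arcs merge.

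(c) \emph{The two extents of an arc between two faces sum to at most $66$.} Otherwise, by \ref{ss:pieces}, erasing the arc merges the two faces into one face of the higher class.

(d) \emph{An arc between a face and side $i$ has extent at most $129$, and at most $63$ if $Z_i$ is closed.} Otherwise we can erase the arc and reroute $u_i$ around the face.

Suppose there are $N\ge1$ faces. The vertex at infinity has degree $q$, and all other endpoints of arcs have degree at least $3$. By Euler's formula there are at most $3N+2q-3$ arcs. The $q$ arcs at infinity border no face, so at most $3N+q-3$ arcs do. We now add up the extents, noting that $129=66+63$. For $q=3$ we get
\[
nN\le 66\cdot3N+63\cdot2N=324N.
\]
For $q=4$ and $N\ge2$ we get $nN\le66(3N+1)+63N\le294N$. For $q=4$ and $N=1$ we get $n\le3\cdot63+129=318$. Each of these contradicts $n\ge325$.
\end{proof}

\begin{corollary}\label{co:helly}
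The following hold in $\Ga_{<\al}$.
\begin{enumerate}
\item A semiclosed graph embeds. In particular, each $Y_\be$ embeds.
\item The intersection of two semiclosed subgraphs is connected or empty.
\item If two semiclosed subgraphs and a closed one meet pairwise, they have a common vertex.
\item Let $Z_1,\dots,Z_4$ be semiclosed subgraphs, at least three of them closed. If each meets the next in cyclic order, then $Z_1$ meets $Z_3$ or $Z_2$ meets $Z_4$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Proposition~\ref{pr:polygon} with $q=1,2,3,4$. The resulting loop lifts to a loop in the tree $\Ga_0$, where the assertions are clear.
\end{proof}

\subsection{}\label{ss:transport}
A nonempty intersection of two closed subgraphs is therefore closed. Suppose $Z$ is closed in $\Ga_{<\be}$ and its paths have extent at most $63$ in $Y_\ga$ for $\be\le\ga<\al$. Then $Z$ embeds in $\Ga_{<\al}$ as a closed subgraph, and we identify it with its image. A subgraph of $Z$ is then closed in $\Ga_{<\be}$ if and only if it is closed in $\Ga_{<\al}$.

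By (T2), the stabilizer of a cell of class $\be>0$ is a conjugate of $\langle a_\be\rangle$, which has order $n$ and rotates the cell. We call an element \emph{elliptic} if it stabilizes a cell. Its order then divides $n$.

\section{Neighborhoods}\label{s:nbhd}

In this section $E$ is a cell of positive class in $\Ga_{<\al}$. If class $\al$ is defined and satisfies (T1)--(T4), then $E$ may also be an unrolled cell of class $\al$.

On a cell, $\pi$ is defined modulo $n$ and changes by at most $3$ along an edge. Whenever we add extents below, the union in question occupies an arc of length less than $n-3$. So extents can be computed as lengths of intervals.

\begin{lemma}\label{lm:shadow}
Let $Z$ be semiclosed. Let $U$ be a union of closed subgraphs $M$, each meeting $Z$ and satisfying $\ext_E(M)\le b$, where $b\le63$. If $Z$ meets $E$, then every vertex of $E\cap U$ is within $b$ of $E\cap Z$. Otherwise $\ext_E(U)\le2b$.
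\end{lemma}

\begin{proof}
Each nonempty $M\cap E$ is connected. If $Z$ meets $E$, then $M\cap E$ meets $Z$ by \ref{co:helly}(iii). Otherwise, let $M$ and $M'$ meet $E$. By \ref{co:helly}(iv), applied to $E,M,Z,M'$, they meet each other, and by \ref{co:helly}(iii) they meet in $E$. So the graphs $M\cap E$ occupy pairwise intersecting intervals of length at most $b$.
\end{proof}

\begin{proposition}\label{pr:nbhd}
Let $Z$ be a semiclosed subgraph and $s\ge0$.
\begin{enumerate}
\item Let $E$ have rank greater than $s$. If $Z$ meets $E$, then every vertex of $E\cap Z^{(s)}$ is within $3$ of $E\cap Z$. Otherwise $\ext_E(Z^{(s)})\le6$.
\item If $\ext_E(Z)\le57$ for every cell $E\not\subset Z$ of rank greater than $s$, then $Z^{(s)}$ is closed.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $\al$ and then on $s$; the case $s=0$ is trivial. By (T1) and (T2), the hypothesis of (ii) holds when $Z$ is a cell of rank at most $s+1$.

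First we check that (T3) for a class $\be<\al$ persists in $\Ga_{<\al}$. Let $M$ have rank less than $r(\be)$. The graph $M^{(r(\be)-2)}$ formed in $\Ga_{<\be}$ is closed there by induction. By (T3) its paths have extent at most $3$ in $Y_\ga$ for $\be\le\ga<\al$. So it embeds in $\Ga_{<\al}$, and its image is the neighborhood formed there.

(i) The graph $Z^{(s)}$ is the union of the graphs $M^{(s-1)}$, where $M$ runs over the cells of rank at most $s$ meeting $Z$. These graphs are closed by induction, and $\ext_E(M^{(s-1)})\le3$ by (T3). Apply Lemma~\ref{lm:shadow}.

(ii) Put $Z_s=Z$ and $Z_{t-1}=N_t(Z_t)$, so that $Z_t^{(t)}=Z_0=Z^{(s)}$. We prove by descending induction on $t$ that $Z_t$ is semiclosed, and that $\ext_E(Z_0)\le63$ for every cell $E\not\subset Z_t$ of rank greater than $t$. For $t=s$ this follows from (i).

Assume it for some $t\ge1$, and let $E\not\subset Z_{t-1}$ have rank at most $t$. Then $E$ misses $Z_t$. Each cell $M$ forming $N_t(Z_t)$ has $\ext_E(M)\le63$, and $\ext_E(M)\le27$ if $E$ has rank $t$. By Lemma~\ref{lm:shadow}, $\ext_E(Z_{t-1})$ is at most $126$, and at most $54$ if $E$ has rank $t$. So $Z_{t-1}$ is semiclosed. By (i), $\ext_E(Z_0)\le60$ if $E$ has rank $t$. This completes the step, and the case $t=0$ is the assertion.
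\end{proof}

\section{Geodesic chains}\label{s:geod}

\subsection{}
Give each class a weight $w(\be)\in[1,2)$, strictly increasing in $\be$, with $w(0)=1$. A \emph{chain} is a sequence of cells, its \emph{members}, in which consecutive members meet. Its length is the sum, over consecutive pairs, of the mean of their weights. Since the weights form a well ordered set, so do the lengths. We obtain a metric $\de$ on the cells of $\Ga_{<\al}$ in which distances are attained. A \emph{geodesic} is a chain all of whose finite subchains are shortest. We also use a chain to denote the union of its members.

For $0<j<\al$, let $\tG_j$ be the graph $\Ga_{<j}$ in which the unrolled cells of class $j$ are also allowed as members of chains. Closedness in $\tG_j$ means closedness in $\Ga_{<j}$. In the rest of this section we work in $\Ga_j$ or $\tG_j$. The cells of class $j$, rolled or unrolled respectively, are the \emph{top cells}. We write $Z^+=Z^{(r(j)-1)}$.

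\begin{lemma}\label{lm:geod}
Let $\ga$ be a geodesic and $E$ a cell which is not a member of it. Then $E$ meets at most three members, and they are consecutive. If it meets three, the class of the middle one is at most that of $E$. The graph $\ga$ is semiclosed and $\ga^+$ is closed. If $E$ is a top cell, then $\ext_E(\ga)\le9$.
\end{lemma}

\begin{proof}
If $E$ meets two members, those between them have total weight at most $w(E)<2$. This gives the first two assertions. So if $E$ lies in no member, then $\ext_E(\ga)\le63+3+63$. The bound improves to $27+3+27$ if $E$ has rank $r(j)$, and to $9$ if $E$ is a top cell. Proposition~\ref{pr:nbhd}(ii) shows that $\ga^+$ is closed.
\end{proof}

\begin{definition}
Let a top cell $F$ have neighbors $D$ and $D'$ in a chain. The graphs $D\cap F$ and $F\cap D'$ are the \emph{entry} and \emph{exit gates} of $F$. Each has extent at most $3$ in $F$. The \emph{gap} at $F$ is the least extent of a path in $F$ joining the two gates. We call $F$ a \emph{marker} if the gap is at least $16$.
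\end{definition}

\begin{lemma}[crossing a marker]\label{lm:cross}
Let $F$ be a top cell in a chain $L,F,R$, where $L,F$ and $F,R$ are geodesics and $L,R$ are nonempty. Let $K$ be semiclosed.
\begin{enumerate}
\item If $K$ meets $L$ and $F$, it contains a vertex of the entry gate. The same holds for $R$ and the exit gate.
\item If $F$ is a marker and $K$ meets $L^+$ and $R^+$, then $\ext_F(K)\ge10$. If $K$ meets $L$ and $R$, it contains vertices of both gates, so $\ext_F(K)\ge16$.
\item If $F$ is a marker, it is a member of every geodesic meeting $L$ and $R$. The chain $L,F,R$ is then a geodesic.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The graph $K\cap(L\cup F)$ is connected, and $L\cap F$ is the entry gate.

(ii) By \ref{pr:nbhd}(i), the graphs $L^+\cap F$ and $R^+\cap F$ lie within $3$ of the respective gates. So $L^+$ misses $R^+$, by \ref{co:helly}(iii). By \ref{co:helly}(iv), $K$ meets $F$. By \ref{co:helly}(iii), the connected graph $K\cap F$ meets both $L^+$ and $R^+$. This gives the first assertion, and the second follows from (i).

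(iii) The first assertion follows from (ii) and Lemma~\ref{lm:geod}. Apply it to geodesics from members of $L$ to members of $R$ to get the second.
\end{proof}

\subsection{}\label{ss:axis}
An \emph{axis} of an element $g$ is a bi-infinite geodesic on which $g$ acts by a positive shift. We write $\tau(g)$ for the length of its period. By the triangle inequality applied to high powers of $g$, we have $\de(D,g^tD)\ge t\tau(g)$ for every cell $D$ and $t\ge1$. So $\tau(g)$ does not depend on the axis, and every $g$-periodic chain with period of length at most $\tau(g)$ is an axis.

Suppose the cells $g^sD$, $s\in\mathbb Z$, are distinct and any finitely many of them lie on a common geodesic. Then $\de(D,g^sD)=|s|\,\de(D,gD)$. Hence the translates of any geodesic from $D$ to $gD$ form an axis.

\begin{lemma}\label{lm:twoaxes}
Let $A$ and $A'$ be axes of $g$, and let $F$ be a marker of $A$. Then $F$ is a member of $A'$, and the two gaps at $F$ differ by at most $6$.
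\end{lemma}

\begin{proof}
Let $\ga$ be a geodesic from a member of $A$ to a member of $A'$. The graph $\ga^+$ is a union of cells at bounded distance from $\ga$, so it misses $g^t\ga^+$ for large $t$. By \ref{co:helly}(iv), $A^+$ meets $A'^+$, and their intersection is $g$-invariant. By \ref{lm:cross}(ii), $A'^+$ has extent at least $10$ in each $g^sF$. So $A'$ meets each $g^sF$, by \ref{pr:nbhd}(i), and has each of them as a member, by \ref{lm:cross}(iii). By \ref{lm:cross}(i), the two entry gates at $F$ meet, and so do the two exit gates.
\end{proof}

\begin{lemma}\label{lm:stab}
An element $g\in G_j$ that stabilizes two distinct top cells of $\Ga_j$ is trivial.
\end{lemma}

\begin{proof}
Let $F,R$ be a geodesic from one of the cells to the other. For $h\in\langle g\rangle$, the graph $hR$ meets both $F$ and $R$. By \ref{lm:cross}(i), the gate $F\cap R$ meets its translate by $h$. If $g\ne1$, some $h$ rotates $F$ by an amount between $n/3$ and $2n/3$. This is impossible, since the gate has extent at most $3$.
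\end{proof}

\subsection{}\label{ss:pivot}
A \emph{pivot} of an axis $A$ in $\Ga_j$ is a top member lying on every geodesic that joins two members of $A$ on opposite sides of it. Markers are pivots. A geodesic between two members of $A$ can be extended along $A$. It follows that the pivots between two given pivots $X$ and $X'$ are exactly the top cells lying on all geodesics from $X$ to $X'$.

\section{Marked elements}\label{s:marked}

\begin{definition}\label{df:cand}
For $j\ge1$, an element $a\in G_j$ is \emph{marked} if it has an axis with a marker in $\Ga_j$. Every nontrivial element of $G_0$ is also called marked; its axis is its invariant line in the tree $\Ga_0$.

A \emph{candidate at step $\al$} is a pair $(a,j)$ with $j<\al$ and $a\in G_j$ marked, such that:
\begin{itemize}
\item the image of $a$ in $G_{<\al}$ is not elliptic;
\item for $j<i<\al$, the image of $a$ in $G_{<i}$ has no axis with a marker in $\tG_i$.
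\end{itemize}
Its \emph{key} is $(j,\tau(a))$. Keys are well ordered lexicographically.
\end{definition}

Note that $(a,j)$ is then also a candidate at every step $i$ with $j<i<\al$.

\begin{proposition}\label{pr:descent}
Every non-elliptic element $g\in G_{<\al}$ is the image of a candidate at step $\al$.
\end{proposition}

\begin{proof}
We use induction on $\al$. Choose a cell $D$ for which $\de(D,gD)$ is least. The translates of a geodesic from $D$ to $gD$ form a periodic chain $A$. Call chains obtained in this way \emph{minimal}. Every period of a minimal chain is a geodesic. Let $k$ be the highest class of a member of $A$.

Cells of class at most $k$ embed in $\Ga_{<\al}$, and consecutive members have connected intersection. So $A$ lifts to $\Ga_k$ member by member, uniquely once one member is lifted. The lift is therefore periodic under a lift $g_k\in G_k$ of $g$. Projections do not increase $\de$, so the lift is minimal for $g_k$.

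Let $k<i<\al$, and suppose the image of $g_k$ has an axis with a marker in $\tG_i$. By minimality and \ref{ss:axis}, the image of the lifted chain is an axis too. It has no member of class $i$, contrary to Lemma~\ref{lm:twoaxes}. So if $g_k$ is marked, $(g_k,k)$ is a candidate.

Suppose $g_k$ is not marked; then $k\ge1$. No minimal chain for $g_k$ has a marker, since otherwise it would be an axis by \ref{lm:cross}(iii). Lift our chain further to $\tG_k$. At each unrolled member, choose the unique lift of the next member that gives a gap of at most $15$. The result $\tilde A$ is periodic under a lift $g'\in G_{<k}$ of $g_k$.

Suppose $g'$ has an axis $A'$ with a marker in $\tG_k$. Then $\tilde A$ is an axis as well. By Lemma~\ref{lm:twoaxes}, the gap of $A'$ at the marker lies between $16$ and $21$. So $A'$ projects to a minimal chain for $g_k$ with a marker, a contradiction.

The element $g'$ is not elliptic in $G_{<k}$. By induction it is the image of a candidate at step $k$. By what we have shown for $i=k$ and for $i>k$, this is a candidate at step $\al$.
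\end{proof}

\subsection{}
Let $a\in G_j$ be marked. Fix an axis $A$ with a marker $F$; if $j=0$, let $F$ be any edge of the axis. Put $F_t=a^tF$, and let $B_t$ be the part of $A$ from $F_t$ to the last member before $F_{t+1}$. Put $\hA=A^{(r(j)-1)}$. This is a closed subgraph of $\Ga_j$.

If $j=0$, let $\pi(x)$ be the least $t$ with $x\in B_t$. If $j\ge1$, we use the function $\pi$ of the next lemma. Extents in $\hA$ are measured by $\pi$.

\begin{lemma}\label{lm:pi}
Let $j\ge1$. There is an integer function $\pi$ on the vertices of $\hA$, with $\pi(ax)=\pi(x)+1$, such that:
\begin{enumerate}
\item $|\pi-t|\le1$ on $M^+$ for every member $M$ of $B_t$;
\item if a closed subgraph $K$ contains $x,y\in\hA$ with $\pi(y)-\pi(x)\ge4$, then $K$ contains vertices of both gates of $F_t$ whenever $\pi(x)<t<\pi(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $x\in\hA$. For a closed $K$ that contains $x$ and meets $A$, let $I(K)$ be the set of $t$ such that $K$ meets $B_t$. By \ref{co:helly}(ii) and (iii), these sets are pairwise intersecting intervals.

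Let $x\in M^+$, with $M$ a member of $B_t$. Then $M^+$ has extent at most $9$ in every top cell other than $M$. By \ref{lm:cross}(ii), $I(M^+)\subset[t-1,t+1]$. So the intervals $I(K)$ have a least common element, which we take as $\pi(x)$. This gives (i).

In (ii), part (i) shows that $K$ meets the neighborhoods $L^+$ and $R^+$ of the two halves of $A$ at $F_{\pi(x)+2}$. So $K$ meets $A$, by \ref{lm:cross}(ii). By the definition of $\pi$ it meets $B_{\pi(x)}$ and $B_{\pi(y)}$, and \ref{lm:cross}(ii) applies again.
\end{proof}

\subsection{}\label{ss:cyl}
We now define the \emph{cylinder} $C$ of $a$. If $j=0$, put $C=A$.

Let $j\ge1$, and let $X$ be a top member of $A$ which is not a pivot. It lies between some $F_t$ and $F_{t+1}$, and some geodesic from $F_t$ to $F_{t+1}$ does not have $X$ as a member. The translates of this geodesic form an axis $A_X$. Choose such an axis for each of the finitely many $\langle a\rangle$-orbits of these members, and put
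\[
C=A^+\cap\bigcap A_X^+ .
\]
Then $C$ is closed and $a$-invariant, and it contains every $F_t$. For each top cell $E$ which is not a pivot of $A$, we have $C\subset A'^+$ for some axis $A'$ that does not have $E$ as a member.

The next lemma compares an axis with chains that use higher classes.

\begin{lemma}\label{lm:compare}
Let $a\in G_j$ be marked and $j<i<\al$. Work in $\Ga_i$ or $\tG_i$, and assume that paths in $\hA$ have extent at most $63$ in all rolled cells of class greater than $j$. Put $c=3$ if $r(j)<r(i)$, and $c=6$ otherwise. Let $E$ be a top cell such that $\pi$ is bounded on $\hA\cap E$. Let $Z$ be semiclosed and meet $A$ sufficiently far on both sides of $\hA\cap E$.

If $Z$ meets $E$, then every vertex of $\hA\cap E$ is within $c$ of $Z\cap E$. Otherwise $\ext_E(\hA)\le2c$.
\end{lemma}

\begin{proof}
The graph $\hA$ embeds, and $A$ remains semiclosed. So $Z\cap A$ is connected. Hence $Z$ meets every member $M$ of $A$ for which $M^{(r(j)-1)}$ meets $E$. If $r(j)<r(i)$, these neighborhoods are closed and have extent at most $3$ in $E$, by (T3), and we apply Lemma~\ref{lm:shadow} to them. Otherwise we apply Lemma~\ref{lm:shadow} to the members $M$ themselves, and then \ref{pr:nbhd}(i) to $A$.
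\end{proof}

\section{Overlapping periodicity}\label{s:overlap}

\subsection{}\label{ss:rule}
From now on the classes are constructed by the following rule. If $G_{<\al}$ has a non-elliptic element, choose a candidate $(a,j)$ at step $\al$ with the least key. Let $a_\al$ and $C_\al$ be the images of $a$ and its cylinder, with the function $\pi$ constructed above, and put $r(\al)=r(j)+1$.

We assume that all classes less than $\al$ were obtained in this way and satisfy (T1)--(T4), and that Proposition~\ref{pr:cand} below holds at all earlier steps.

If $(e,j)$ is a candidate at step $\al$, its key is at least that of every candidate chosen earlier. For a step $i>j$ this holds because $(e,j)$ was a candidate at that step, and for $i\le j$ it is clear. In particular, the rule makes ranks non-decreasing.

\begin{lemma}\label{lm:FW}
Let $1\le j<\al$, and assume that $G_j$ has no involutions. Let $A$ be an axis of $a$ in $\Ga_j$ and $g\in G_j$. If $A$ and $gA$ have two common pivots at distance at least $\tau(a)$, then $g$ commutes with $a$ and shifts the sequence of pivots of $A$.
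\end{lemma}

\begin{proof}
By Lemma~\ref{lm:stab}, an element interchanging two distinct top cells would be an involution. So there is no such element.

Number the pivots of $A$ in order as $X_s$, with $aX_s=X_{s+k}$. By \ref{ss:pivot}, we can choose this numbering, and number the pivots of $gA$ consecutively as $X'_s$, so that $X'_s=X_s$ for $0\le s\le k$. Let $a'$ be that one of $ga^{\pm1}g^{-1}$ for which $a'X'_s=X'_{s+k}$.

By periodicity, $(X'_s,X'_{s+1})$ is a translate of $(X_s,X_{s+1})$ for every $s$. Let $T_s$ and $T'_s$ be the $G_j$-orbits of the triples $(X_{s-1},X_s,X_{s+1})$ and $(X'_{s-1},X'_s,X'_{s+1})$. Then $T_s=T'_s$ for $s\not\equiv0\pmod k$.

Suppose $gX_s=X'_{c-s}$ for all $s$. Replacing $g$ by $a'g$ adds $k$ to $c$. So we may assume either $c=2s+1$ for some $s$, or $c=2s$ with $s\not\equiv0\pmod k$. In the first case some element interchanges $X_s$ and $X_{s+1}$. In the second, some element interchanges $X_{s-1}$ and $X_{s+1}$. Both are impossible.

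Hence $gX_s=X'_{c+s}$ and $a'=gag^{-1}$. The lists $T_0,\dots,T_{k-1}$ and $T'_0,\dots,T'_{k-1}$ are cyclic shifts of each other, and they agree outside position $0$. So $T_0=T'_0$. An element carrying the one triple to the other fixes $X_0$ and $X_1$, and is therefore trivial. Thus $X'_{-1}=X_{-1}$. Now $a$ and $a'$ agree on $X_{-1}$ and $X_0$, so $a=a'$. It follows that $X'_s=X_s$ for all $s$.
\end{proof}

\begin{lemma}\label{lm:three}
Let $(e,j)$ be a candidate at step $\al$ with $j\ge1$, with axis $A$, markers $F_t$ and cylinder $C$. Assume that $G_j$ has no involutions. Let $D\subset\Ga_j$ be one of the following:
\begin{itemize}
\item[(a)] a translate of the cylinder of the candidate $(d,j')$ chosen at a step $i$ with $j<i<\al$;
\item[(b)] a translate $gC$.
\end{itemize}
Suppose that $D$ meets $F_1,F_2,F_3$, and contains vertices of the entry gate of $F_1$ and of the exit gate of $F_3$. In case \textup{(a)} with $r(j')<r(j)$, it suffices that these two vertices be within $3$ of the gates.

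Then \textup{(a)} is impossible. In case \textup{(b)}, $g$ commutes with $e$ and shifts the pivots of $A$.
\end{lemma}

\begin{proof}
In case (b) put $d=geg^{-1}$ and $j'=j$. In case (a) we have $j'\le j$ by \ref{ss:rule}, and we conjugate $d$ so that $D$ is its cylinder. Let $A_d$ be the axis of $d$ from which $D$ was built.

By \ref{lm:cross}(i), $D$ contains vertices of the remaining four gates of $F_1,F_2,F_3$. So its extent in each of these cells is at least $16$, or at least $13$ if $r(j')<r(j)$.

\emph{Claim: $F_1,F_2,F_3$ are pivots of an axis $A'$ of $d$ in $\Ga_j$.}

First let $j'=j$, and put $A'=A_d$. Suppose some $F_t$ with $t\in\{1,2,3\}$ is not a pivot. By \ref{ss:cyl}, $D\subset\ga^+$ for an axis $\ga$ not having $F_t$ as a member. By \ref{pr:nbhd}(i), $\ga$ meets $F_1,F_2,F_3$ and comes within $3$ of the two outer gates. By \ref{lm:cross}(i) it meets the other four gates. So $\ext_{F_t}(\ga)\ge13$, contrary to Lemma~\ref{lm:geod}.

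Now let $j'<j$. Let $\ga$ be any geodesic in $\Ga_j$ joining sufficiently distant members on the two ends of $A_d$. Proposition~\ref{pr:cand} at step $i$ allows us to apply Lemma~\ref{lm:compare} to $A_d$, $\ga$ and each of $F_1,F_2,F_3$. Since $13>6$ and $16>12$, the geodesic $\ga$ meets all three cells. It comes within $6$ of the two outer gates: the distance is at most $3+3$ if $r(j')<r(j)$, and at most $0+6$ otherwise. It meets the other four gates by \ref{lm:cross}(i). So $\ext_{F_t}(\ga)\ge10$, and $F_t$ is a member of $\ga$, for $t=1,2,3$.

The same holds for any finite set of translates $d^sF_t$. The element $d$ has infinite order in $G_j$, since $D$ embeds. By \ref{ss:axis}, $d$ has an axis $A'$ through $F_2$. Any geodesic from $d^{-s}F_2$ to $d^sF_2$ can be substituted for the corresponding part of such a $\ga$. For large $s$ it must therefore pass through $F_1,F_2,F_3$. This proves the claim.

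In case (b), Lemma~\ref{lm:FW} finishes the proof. In case (a), let $\tau(d)$ be the period of $A'$. We distinguish two cases.

\emph{Case 1: $\tau(d)\le\tau(e)$.} The cells $F_2$ and $F_3$ are common pivots of $A'$ and $eA'$. By Lemma~\ref{lm:FW}, $e$ commutes with $d$. So $D$ and $eD$ are both $d$-invariant, and both meet every $d^sF_2$. By \ref{co:helly}(iv) they meet. Their intersection is connected and $d$-invariant, so it has infinite extent in $D$. By (T2) for class $i$, the image of $e$ in $G_{<i}$ lies in $\langle d\rangle$. Then $e$ is elliptic in $G_{<\al}$, a contradiction.

\emph{Case 2: $\tau(d)>\tau(e)$.} Then $j'<j$, by the order of keys. Replacing $d$ by $d^{-1}$ if necessary, we may assume that both $F_3$ and $dF_1$ lie strictly between $F_2$ and $dF_2$ on $A'$.

We form a geodesic from $F_2$ to $dF_2$ which begins with the part of $A$ from $F_2$ to $F_3$ and ends along $dA$. If $dF_1$ does not precede $F_3$, we go along $A'$ to $dF_1$ and then follow $dA$. Otherwise the pivot $F_3$ lies on the part of $dA$ from $dF_1$ to $dF_2$, and we follow $dA$ from there. The translates of this geodesic form an axis $A''$ of $d$. In it $F_2$ has the same neighbors as in $A$, so $F_2$ is a marker of $A''$.

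The graph $A''\cap D$ is connected and $d$-invariant, so it meets the intersection of any two consecutive members of $A''$. Since $j'<j$, the graph $D$ lifts isomorphically to $\Ga_{<j}$, and the members of $A''$ lift along with it. This gives a periodic chain in $\tG_j$ for the image of the candidate $(d,j')$. The lift is a geodesic because its projection is, and lifting does not decrease gaps. So it is an axis with a marker. This contradicts Definition~\ref{df:cand}, as $j'<j<i$.
\end{proof}

\begin{proposition}\label{pr:cand}
Let $(e,j)$ be a candidate at step $\al$, with axis $A$. Let $0<i<\al$, and let a path in $\hA$ have the same label as a path in $Y_i$. Then:
\begin{enumerate}
\item the first path has extent at most $3$;
\item if $i>j$, the second has extent at most $33$, and at most $27$ if $r(j)<r(i)$.
\end{enumerate}
Consequently $\hA$ embeds in $\Ga_{<\al}$ as a closed subgraph. Also, $G_j$ has no involutions.
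\end{proposition}

\begin{proof}
We use induction on $j$, and first exclude involutions. For $j=0$ there are none. An involution in $G_j$ is not elliptic, since $n$ is odd. By Proposition~\ref{pr:descent} it is the image of a candidate $(h,k)$ at step $j+1$. If $k=j$, then $h$ has an axis in $\Ga_j$. If $k<j$, the neighborhood of its axis embeds in $\Ga_j$ by induction. In both cases $h$ has infinite order in $G_j$, a contradiction.

(i) Suppose the first path has extent at least $4$.

If $j=0$, then by the order of keys $C_i$ is a line whose period is no longer than that of $A$. The path is longer than three periods of $A$. By the Fine--Wilf theorem, $A$ is a translate of this line. By (T2) the element $e$ is then elliptic in $G_{<\al}$, a contradiction.

Let $j\ge1$. The path lies in a closed subgraph $D$ of $\Ga_j$, which is a cell if $i\le j$ and a translate of the cylinder chosen at step $i$ if $i>j$. By \ref{lm:pi}(ii), $D$ contains vertices of both gates of three consecutive markers. If $i\le j$, this contradicts (T2) for a marker other than $D$. If $i>j$, it contradicts Lemma~\ref{lm:three}.

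(ii) We use induction on $i$, so $\hA$ embeds in $\Ga_{<i}$ as a closed subgraph. Work in $\tG_i$ and let $c$ be as in Lemma~\ref{lm:compare}. Suppose $\ext_E(\hA)>21+2c$ for an unrolled cell $E$. By (i), $\pi$ is bounded on the connected graph $\hA\cap E$. In particular, the cells $e^sE$ are distinct. They meet $A$, by \ref{pr:nbhd}(i).

Let $\ga$ be a geodesic whose end members meet $A$ sufficiently far on the two sides of $E$. We claim that $E$ is a marker of $\ga$. If $E$ is not a member, then $\ext_E(\ga)\le9$, contrary to Lemma~\ref{lm:compare}.

Suppose $E$ is a member with gap at most $15$. By (T4), two vertices realizing the gap lie in a closed subgraph $T\subset E$ which extends by at most $2$ beyond each of them. Replace $E$ by $T$ in $\ga$ and call the union $Z$. Then $\ext_E(Z)\le15+3+3=21$. A rolled cell not contained in $Z$ meets at most three consecutive members of $\ga$, and if it meets three, the middle one is not $E$. So $Z$ is semiclosed, as in Lemma~\ref{lm:geod}. This again contradicts Lemma~\ref{lm:compare}, and the claim follows.

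By the claim, any finitely many of the cells $e^sE$ lie on a common geodesic. So $e$ has an axis through $E$, by \ref{ss:axis}. Applying the claim to a long part of this axis shows that $E$ is a marker of it, contrary to Definition~\ref{df:cand}.

The embedding assertion follows from \ref{ss:transport}.
\end{proof}

\section{A graded presentation for the Burnside group}\label{s:final}

\begin{proposition}\label{pr:step}
The class $\al$ defined in \ref{ss:rule} satisfies \textup{(T1)--(T4)}.
\end{proposition}

\begin{proof}
Let $(e,j)$ be the chosen candidate, with axis $A$ and cylinder $C\subset\hA$. We identify $\hA$ with its image in $\Ga_{<\al}$.

(T1) The cylinder is closed in $\Ga_j$, and therefore in $\Ga_{<\al}$ by \ref{pr:cand}(ii). A class $i$ of rank $r(\al)$ has $r(i)>r(j)$, so the bound $27$ also comes from \ref{pr:cand}(ii).

(T2) For cells of positive class this is \ref{pr:cand}(i). For edges it follows from \ref{lm:pi}(i) if $j\ge1$, and is clear if $j=0$.

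A path common to $C$ and a translate of $C$ lifts to a path in some $C\cap gC$ in $\Ga_j$. Suppose it has extent at least $4$. If $j\ge1$, then $g$ shifts the pivots of $A$, by \ref{lm:pi}(ii) and Lemma~\ref{lm:three}. The group of all elements that shift the pivots is infinite cyclic, by Lemma~\ref{lm:stab}. If $j=0$, then $g$ shifts the line $A$, by the Fine--Wilf theorem, and the group of all such elements is again infinite cyclic.

In either case, choose a generator $h$ of this group with $e=h^k$ and $k\ge1$. Suppose $k\ge2$. Then $h$ is not elliptic in $G_{<\al}$. For $j<i<\al$ it has no axis with a marker in $\tG_i$, since this would also be an axis of $e$. By Proposition~\ref{pr:descent} in $G_j$, the element $h$ is the image of a candidate at step $j+1$, which is therefore a candidate at step $\al$. Its key either has first coordinate less than $j$ or equals $(j,\tau(e)/k)$. This contradicts the choice of $e$. So $k=1$ and $g\in\langle e\rangle$.

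(T3) If $j=0$, then $r(\al)=1$ and $M$ is an edge, so (T2) applies. Let $j\ge1$, and let $M$ have rank at most $r(j)$. The graph $Z=M^{(r(j)-1)}$ is closed by \ref{pr:nbhd}(ii). Suppose $\ext_C(Z)\ge4$. Apply \ref{lm:pi}(ii) to $Z\cap\hA$. It shows that $Z$ contains vertices of both gates of three consecutive markers, say $F_1,F_2,F_3$. By \ref{pr:nbhd}(i), $M$ meets these markers and comes within $3$ of each gate.

If $M$ has class at most $j$, this contradicts (T2) for a marker other than $M$. Otherwise $M$ has class $i>j$. The candidate $(d,j')$ chosen at step $i$ satisfies $r(j')=r(i)-1<r(j)$. The connected graph $M\cap\hA$, viewed in $\Ga_j$, lies in a translate of the cylinder of $d$. This contradicts Lemma~\ref{lm:three}.

(T4) If $j=0$, take a segment of $A$. If $j\ge1$, take the intersection of $C$ with
\[
(B_{\pi(x)-1}\cup\dots\cup B_{\pi(y)+1})^{(r(j)-1)}.
\]
It is closed by Lemma~\ref{lm:geod} and \ref{ss:transport}. By \ref{lm:pi}(i), it contains $x$ and $y$, and $\pi$ has the required range on it.
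\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:pres}]
Apply the rule \ref{ss:rule} by transfinite recursion, as long as there are non-elliptic elements. A word representing $a_\al$ is not elliptic in $G_{<\al}$ and is elliptic in all later groups. So these words are distinct, and the construction stops at a countable ordinal $\kappa$.

The weights can be assigned along the way. Number all words by integers greater than $1$, let $\nu(\be)$ be the number of a word representing $a_\be$, and put $w(\al)=1+\sum_{0<\be\le\al}2^{-\nu(\be)}$.

By Proposition~\ref{pr:step}, the presentation satisfies (T1)--(T4). Every element of $G_{<\kappa}$ is elliptic, so this group satisfies the identity $x^n=1$. All its defining relators are $n$-th powers. Hence it is $B(m,n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:power}]
Let $W$ be a nonempty freely reduced word equal to $1$ in $B(m,n)$. The segment labeled $W$ does not embed in the Cayley graph, so it is not closed, by \ref{co:helly}(i). Hence some subword of $W$ labels a path of extent at least $16$ in some $C_\al$. Choose such a subword $W'$ and class $\al$ with $r(\al)$ least. Let $(a,j)$ be the candidate chosen at step $\al$.

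Suppose $j\ge1$. All classes up to $j$ have rank less than $r(\al)$, so the segment labeled $W'$ is closed in $\Ga_j$. By \ref{lm:pi}(ii), it has extent at least $16$ in a marker of the axis of $a$. This marker has rank $r(j)<r(\al)$, contrary to the choice of $\al$.

So $j=0$, and $C_\al$ is a periodic line. A path of extent at least $16$ in it contains $15$ consecutive periods.
\end{proof}

\end{document}
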